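\documentclass[12pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\auth}{\textsc}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\GO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\ub}{\overline u}

\begin{document}

\title{Systems of two conservation laws:\\
Genuine nonlinearity, bounded data,\\
and divergence of the vanishing viscosity method}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider bounded solutions to strictly hyperbolic, genuinely nonlinear systems of two
conservation laws in one space variable. By DiPerna's theorem, a subsequence of the viscous
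approximations converges to an entropy solution. We show that the limit {\sl need not be unique.}
First, we construct a genuinely nonlinear flux, arbitrarily close to a linear one, which has a
uniformly convex entropy and an invariant rectangle. Second, we identify a mechanism of
{\sl ignition,} by which a wave of the second family sustains itself by absorbing oscillations
of the first family. Third, we exhibit a single initial datum, smooth except at one point, for
which ignition is switched on and off infinitely often as the viscosity decreases. The viscous
approximations then have a continuum of distinct limits, and each limit satisfies {\sl all} the
convex entropy inequalities. As an application, we obtain a smooth, strictly hyperbolic system of
two equations for which the same phenomenon occurs with data of arbitrarily small amplitude.
\end{abstract}

\section{Introduction}

This paper is devoted to the Cauchy problem for strictly hyperbolic systems of two conservation
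laws, with initial data that are merely bounded. We ask whether the vanishing viscosity method
selects a single solution. The answer turns out to be negative, even for genuinely nonlinear
systems with a uniformly convex entropy, the identity viscosity matrix, and approximations that
obey a uniform sup-norm bound.

Recall that the question is settled for data with small total variation. Solutions were
constructed by \auth{Glimm} \cite{Glimm} and, through front tracking and for an arbitrary flux, by
\auth{Glass and LeFloch} \cite{GlassLeFloch}. The whole family of viscous approximations
converges, as was proved by \auth{Bianchini and Bressan} \cite{BianchiniBressan}. The paper
\cite{GlassLeFloch} also shows that a generic flux is {\sl nondegenerate,} a condition of which
genuine nonlinearity is the strongest form. For two equations, genuine nonlinearity can replace
the bound on the variation as far as existence is concerned. \auth{Glimm and Lax} \cite{GlimmLax}
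(see also \auth{Bianchini, Colombo, and Monti} \cite{BCM}) solved the problem for data with small
sup norm. \auth{DiPerna} \cite{DiPerna} showed by compensated compactness that uniformly bounded
viscous approximations have a strongly convergent {\sl subsequence,} whatever the size of the data.

Whether DiPerna's limit is unique is recorded as an open question by
\auth{Bressan, Marconi, and Vaidya} \cite{BMV}. Well-posedness for bounded data is known for Temple
systems (\auth{Bressan and Goatin} \cite{BressanGoatin}) and for a class of triangular systems
(\auth{Bressan, Guerra, and Shen} \cite{BGS}). For data of small amplitude and with some fractional
regularity, uniqueness of the Glimm--Lax solution was established in \cite{BMV} and by
\auth{Cheng, Faile, and Krupa} \cite{CFK}.

The negative results that we know of concern either more equations or weaker notions of solution.
Ill-posedness in $L^\infty$ for three equations was pointed out by \auth{Bressan and Shen}
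\cite{BressanShen}, and \auth{Sever} \cite{Sever} showed that an entropy inequality may fail to
single out one solution of a Riemann problem. For two equations, convex integration has been
carried out without an entropy condition by \auth{Chen, Vasseur, and Yu} \cite{CVY}, and under a
single entropy inequality by \auth{Krupa} \cite{Krupa}. Limits of viscous approximations are much
more constrained, since they satisfy the inequalities associated with the infinitely many convex
entropies of the system.

Our construction rests on the following mechanism. The unknown is $u=(v,z)$. The component $v$
oscillates rapidly and travels to the left with a speed close to $-1$, while $z$ moves slowly. The
oscillations contribute a mean term, proportional to the average of $-v^2$, to the flux of $z$. As
long as a certain Riemann invariant $w$ stays below a threshold, the first field is so weakly
nonlinear that the oscillations cross the line $x=0$ undamped. If instead $w$ exceeds the threshold
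in some layer, the oscillations break and are absorbed there. The mean flux then drops across the
layer, so that $z$ accumulates in it and keeps $w$ above the threshold. We call this
{\sl ignition,} by analogy with the detonation waves in the combustion model of \auth{Majda}
\cite{Majda}; here the role of the fuel is played by the oscillations of a conserved quantity.
If the wavelength is proportional to the distance to the origin, ignition can start at an
arbitrarily small scale and still have an effect of fixed size at time $1$.

The viscosity itself provides the switch. We insert in the data a packet of very fine oscillations
at a scale $r$. When the viscosity is a suitable multiple of $r$, the packet is damped at once and
this triggers ignition. When the viscosity is much smaller, the packet passes through and nothing
happens. A sequence of packets at well-separated scales makes the approximations alternate between
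the two regimes.

In summary, the extraction of a subsequence in DiPerna's theorem cannot be dispensed with. Neither
the full family of entropy inequalities nor the property of being a vanishing viscosity limit
characterizes a unique bounded solution. Our flux is designed for the purpose, and we make no claim
about the equations of gas dynamics. Nor is there any conflict with \cite{BMV,CFK}, where the
amplitude must be small in terms of the constant of genuine nonlinearity.

The paper is organized as follows. Section~\ref{S2} states the results and collects standard facts
on the viscous system. The flux and the initial data are defined in Section~\ref{S3}.
Section~\ref{S4} treats the solutions that remain below the threshold, and Section~\ref{S5} those
that ignite. The two regimes are combined in Section~\ref{S6}.

\section{Vanishing viscosity limits with bounded data}
\label{S2}

\subsection{Notation}

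We consider the system
\begin{equation}
\del_t u+\del_x f(u)=0,\qquad u=(v,z)\in\RR^2,\quad t\ge0,\ x\in\RR,
\label{hyp}
\end{equation}
together with its viscous approximation
\begin{equation}
\del_t u^\eps+\del_x f(u^\eps)=\eps\,\del_x^2u^\eps,\qquad u^\eps(0,\cdot)=u_0 .
\label{visc}
\end{equation}
The datum $u_0$ does not depend on $\eps$. We set
$$
K:=[-3,3]\times[-2,2],\qquad K':=[-5,5]^2,\qquad f^0(v,z):=(-v,0).
$$
The flux will be defined on $K'$, and the solutions will take their values in $K$. The eigenvalues
of $Df$ are denoted by $\lam_1<\lam_2$. The $j$-field is {\bf genuinely nonlinear} if the
derivative of $\lam_j$ along the integral curves of the $j$-th eigenvector never vanishes. An
{\bf entropy pair} $(\eta,\psi)$ consists of two $C^2$ functions on $K$ with $D\psi=D\eta\,Df$. A
$K$-valued function $u$ is an {\bf entropy solution} with datum $u_0$ if
$$
\iint_{t>0}\big(\eta(u)\,\zeta_t+\psi(u)\,\zeta_x\big)\,dxdt+\int_\RR\eta(u_0)\,\zeta(0,x)\,dx\ge0
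$$
for every test-function $\zeta\ge0$ and {\sl every} entropy pair with $\eta$ convex. This includes
the weak form of \eqref{hyp}.

To a solution of \eqref{visc} we associate its {\bf potential} $U=(V,Z)$, defined by
\begin{equation}
U_x=u,\qquad U_t=-f(u)+\eps\,u_x,\qquad U(0,0)=0,
\label{pot}
\end{equation}
and we write $(V_0,Z_0):=U(0,\cdot)$. The same definition, with $\eps=0$, applies to weak solutions
of \eqref{hyp}. {\bf Rescaling by} $r>0$ means replacing $u$, $U$, $\eps$ by $u(rt,rx)$,
$U(rt,rx)/r$, $\eps/r$. A {\bf dyadic} number is an integer power of $2$.

\subsection{Nonuniqueness of the limit}

\begin{theorem} {\rm (Divergence of the vanishing viscosity method.)}
\label{main}
For every integer $m$ and every $\gamma>0$ there exist a smooth flux $f:K'\to\RR^2$ with
$\|f-f^0\|_{C^m}\le\gamma$ and a function $u_0:\RR\to K$ with the following properties.

1. On $K$, the system \eqref{hyp} is strictly hyperbolic, both fields are genuinely nonlinear, and
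there is a uniformly convex entropy. The rectangle $K$ is invariant for \eqref{visc}.

2. The datum $u_0$ is smooth away from $x=0$, is constant outside a bounded interval, and satisfies
$|u_0'(x)|\le C/|x|$.

3. The solutions $u^\eps$ of \eqref{visc} do not converge as $\eps\to0$, even in the sense of
distributions. More precisely, there is a continuum of distinct entropy solutions with datum $u_0$,
each of which is the limit in $L^1_{loc}$ of a sequence $u^{\eps_j}$ with $\eps_j\to0$.
\end{theorem}

The datum only just fails to have bounded variation: its variation on $\{|x|>r\}$ is
$\GO(|\log r|)$ as $r\to0$. If genuine nonlinearity is not required everywhere, the amplitude can
also be made small.

\begin{corollary} {\rm (Data with small amplitude.)}
\label{small}
There exist a smooth, strictly hyperbolic flux on a neighborhood of $0\in\RR^2$, with a uniformly
convex entropy, and data $u_0^n$ with $\|u_0^n\|_{L^\infty}\to0$, such that Properties 2 and 3 of
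Theorem~\ref{main} hold for every $u_0^n$. The corresponding viscous approximations and their
limits are $\GO(\|u^n_0\|_{L^\infty})$ in the sup norm.
\end{corollary}

Hence, in the convergence theorem of \cite{BianchiniBressan}, smallness of the total variation
cannot be replaced by smallness of the sup norm, even for two equations.

\subsection{Standard properties of the viscous system}

We will use the following result of \cite{DiPerna} (see also \cite[Chapter 17]{Dafermos}) only at
the very end of the proof.

\begin{theorem}[DiPerna]
\label{DP}
Let $f$ be smooth, strictly hyperbolic, and genuinely nonlinear in a neighborhood of $K$, and let
it admit a system of Riemann coordinates and a uniformly convex entropy there. Then every sequence
of $K$-valued solutions $u^{\eps_j}$ of \eqref{visc}, with $\eps_j\to0$, has a subsequence which
converges almost everywhere to an entropy solution with datum $u_0$.
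\end{theorem}

All of our fluxes lie in a fixed bounded subset of $C^4(K)$ and satisfy
\begin{equation}
\text{$f_1$ is constant on each side $v=\pm3$ of $K$, and $f_2$ on each side $z=\pm2$.}
\label{sides}
\end{equation}

\begin{lemma}
\label{std}
For such fluxes and for measurable data $u_0:\RR\to K$, the following holds.

1. The problem \eqref{visc} has a unique bounded solution, which is $K$-valued and is smooth for
$t>0$. If $\eps=1$, then $|u_x|+|u_{xx}|\le C$ for $t\ge1$.

2. The potential $U$ depends continuously, for the locally uniform topology on $\{t\geq0\}$, upon
$\eps>0$, upon $f\in C^1(K)$, and upon $u_0$ in the weak-$*$ topology.

3. If $\eps=1$ and $u,\widetilde u$ correspond to $(f,u_0)$ and $(\widetilde f,\widetilde u_0)$,
then
\begin{equation}
|u-\widetilde u|(t,x)\le Ce^{Ct}\Big(\sup_y e^{-|x-y|}\,|u_0-\widetilde u_0|(y)
+\|f(u)-\widetilde f(u)\|_{L^\infty}\Big).
\label{weighted}
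\end{equation}

4. Suppose that there is an entropy $\eta$, with a fixed $C^2$ bound, such that $D^2\eta\ge1/2$.
Then $\eps\,|u_x|^2$ is bounded in $L^1_{loc}(\{t\ge0\})$, uniformly in $\eps\le1$. In particular,
the potentials are locally equicontinuous.
\end{lemma}

\begin{proof}
By \eqref{sides}, each of the functions $v\mp3$, $z\mp2$ solves a linear equation
$y_t+(cy)_x=\eps y_{xx}$ with bounded $c$, and so keeps its sign (compare with \cite{CCS}). The
rest of Item 1 follows from Duhamel's formula. So does Item 3, by Gronwall's lemma in the weighted
norm. For Item 2, parabolic smoothing gives compactness for $t>0$, and every limit solves the
Duhamel equation with the limiting data. Item 4 follows from \eqref{pot} and the identity
\begin{equation}
\del_t\eta(u)+\del_x\psi(u)=\eps\,\del_x^2\eta(u)-\eps\,D^2\eta(u)(u_x,u_x).
\label{entid}
\end{equation}
\end{proof}

\section{A genuinely nonlinear flux with a threshold}
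\label{S3}

\subsection{Definition of the flux}

We fix once and for all the following smooth functions of one variable:
\begin{itemize}
\item $\chi$ is supported in $(-1,1)$, with $0\le\chi\le1$ and $\chi(0)=1$;
\item $P\ge0$ is supported in $(-3,3)$, with $P(v)=v^2$ for $|v|\le2$;
\item $Q$ is even and vanishes on $[-1,1]$, while $Q''$ is non-decreasing on $[0,\infty)$ and
satisfies $Q''\ge2\max|P''|+2$ for $|v|\ge2$.
\end{itemize}
We also set $\Lambda:=1+9\max|\chi''|$. A constant is called {\bf absolute} if it depends on these
choices only.

Given a small $\kappa>0$, we define a coordinate $w=w(v,z)$ on $K'$ by
$$
z=\alpha(v,w):=w+\kappa\,\chi(w)\,v^2 .
$$
Thus $w\le z$, with $w=z$ when $|z|\ge1$, and $|w|\le2$ on $K$. Given a {\bf threshold}
$\theta\in(0,1)$, let $\rho=\rho(w)$ be smooth and non-decreasing, with $\rho=0$ for $w\le\theta$
and $\rho=1$ for $w\ge2\theta$. With two further small parameters $\mu,\nu\ge0$, the flux is
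\begin{equation}
\begin{aligned}
f_1&:=-v+\frac\nu2\,v^2+\mu\,\big(\rho(w)P(v)+Q(v)\big),\\
f_2&:=\Phi(v,w):=\kappa\Lambda\,w^2-\kappa\,\chi(w)\Big(v^2-\frac23\,\nu\,v^3\Big).
\end{aligned}
\label{flux}
\end{equation}
The condition \eqref{sides} clearly holds. We refer to the flux with $\mu=0$ as the
{\bf cold flux;} it coincides with \eqref{flux} in the region $\{w\le\theta,\ |v|\le1\}$. With
$\lam(v):=-1+\nu v$, we have
\begin{equation}
\Phi_v=\lam(v)\,\alpha_v ,
\label{RI}
\end{equation}
so that $w$ is a Riemann invariant of the cold flux. Taking $\kappa\Lambda\le1/4$, we also have
on $K$
\begin{equation}
z+f_2=w+\kappa\Lambda w^2+\GO(\nu)\le\tfrac32\,w_++C\nu .
\label{zf}
\end{equation}

For an entropy pair $(\eta,\psi)$ we use the usual relative quantities
$$
\begin{aligned}
\eta(u|\ub)&:=\eta(u)-\eta(\ub)-D\eta(\ub)(u-\ub),\\
\psi(u|\ub)&:=\psi(u)-\psi(\ub)-D\eta(\ub)\big(f(u)-f(\ub)\big).
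\end{aligned}
$$

\begin{proposition} {\rm (Structure of the flux.)}
\label{structure}
Let $m$, $\gamma>0$, and $s\in(0,1/4]$ be given. If $\kappa$ is small enough, and if $\mu,\nu$ are
small enough in terms of $\kappa$ and $\theta$, then $\|f-f^0\|_{C^m}\le\gamma$ and the following
holds on $K$.

1. The system is strictly hyperbolic and admits Riemann coordinates. If $\nu>0$, both fields are
genuinely nonlinear.

2. There is an entropy pair $(\eta,\psi)$ with $1/2\le D^2\eta\le2$ and
\begin{equation}
-2\,\eta(u|\ub)\le\psi(u|\ub)\le s\,\eta(u|\ub),\qquad u,\ub\in K .
\label{speed}
\end{equation}

3. There is an entropy pair $(\widehat\eta,\widehat\psi)$ which converges to $(v^2,-v^2)$ in
$C^2(K)$ as $\mu,\nu\to0$, the parameters $\kappa,\theta$ being fixed.
\end{proposition}

\subsection{Proof of Proposition~\ref{structure}}

The cold flux tends to $f^0$ in $C^\infty(K')$ as $\kappa,\nu\to0$. For fixed $\kappa,\theta$, the
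flux $f$ tends to the cold flux in $C^\infty(K')$ as $\mu\to0$. This gives the bound on $f-f^0$ and
strict hyperbolicity, with $\lam_1$ close to $-1$ and $\lam_2$ close to $0$.

\subsubsection*{Step 1. The second field.}
For the cold flux, the integral curves of the second field are the lines $v=$ constant, and
$\lam_2=\Phi_w/\alpha_w$. Therefore
$$
\del_w\lam_2=\kappa\Big(2\Lambda-\chi''(w)\big(v^2-\tfrac23\nu v^3\big)+\GO(\kappa)\Big)\ge\kappa
\quad\text{ on }K .
$$
Genuine nonlinearity of this field persists for small $\mu$.

\subsubsection*{Step 2. The first field.}
Here a perturbation argument does not suffice, because $\nu$ will be much smaller than $\mu$.
Write an integral curve of the first field as $w=w(v)$. Along it we have $df_1=\lam_1\,dv$ and
$d\Phi=\lam_1\,d\alpha$. In view of \eqref{RI}, these relations read
$$
\lam_1-\lam(v)=\mu\,\big(\rho P'+Q'+\rho'P\,w'\big),\qquad
(\Phi_w-\lam_1\alpha_w)\,w'=\big(\lam_1-\lam(v)\big)\,\alpha_v .
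$$
The factor $\Phi_w-\lam_1\alpha_w$ is close to $1$. For small $\mu$ we deduce that
$w'=\mu\,(\rho P'+Q')\,E$, where $E=E(v,w)$ is bounded in $C^1$. Since $|Q'|\le2Q''$ for $|v|\le3$,
one more differentiation gives
$$
|w'|+|w''|\le C\mu\,(\rho+Q''),
$$
where $C$ depends on $\kappa$ and $\theta$ only. On the other hand, $\rho P''+Q''\ge(\rho+Q'')/2$ by
the choice of $P$ and $Q$. Consequently, for small $\mu$,
$$
\frac{d\lam_1}{dv}=\nu+\mu\Big(\rho P''+Q''+2\rho'P'w'+\rho''P\,w'^2+\rho'P\,w''\Big)
\ge\nu+\frac\mu4\,(\rho+Q'')\ge\nu .
$$

\subsubsection*{Step 3. Entropies.}
Let $\omega_1(u)$ be the value of $v$ at which the $2$-integral curve through $u$ meets $\{z=0\}$.
Let $\omega_2(u)$ be the value of $z$ at which the $1$-integral curve through $u$ meets $\{v=0\}$.
For $f$ close to $f^0$, the map $(\omega_1,\omega_2)$ is close to the identity and provides Riemann
coordinates. In these coordinates the entropies are the solutions of a linear equation
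$$
\del_{\omega_1}\del_{\omega_2}\eta=c_1\,\del_{\omega_1}\eta+c_2\,\del_{\omega_2}\eta
$$
with smooth coefficients (see \cite{Lax} and \cite[Chapter 12]{Dafermos}). The Goursat problem on
$[-4,4]^2$, with data on the two axes, has a unique solution. This solution depends continuously on
$f$ in the $C^\infty$ topologies.

Let $\eta$ be the solution with data $\omega_1^2/2$ and $\omega_2^2/2$. For $f=f^0$ we have
$\eta=|u|^2/2$ and $\psi(u|\ub)=-(v-\overline v)^2/2$. In general, with $u_\tau:=\ub+\tau(u-\ub)$,
$$
\psi(u|\ub)=\int_0^1\big(D\eta(u_\tau)-D\eta(\ub)\big)\,Df(u_\tau)\,(u-\ub)\,d\tau .
$$
Hence $\psi(u|\ub)=-(v-\overline v)^2/2+o(1)\,|u-\ub|^2$ as $f\to f^0$, and Item 2 follows.

Finally, let $\widehat\eta$ be the solution with data $\omega_1^2$ and $0$. When $\mu=\nu=0$, we
have $\omega_1=v$ and $(v^2,-v^2)$ is an entropy pair, so that $\widehat\eta=v^2$. This gives
Item~3. \qed

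\subsection{The initial data and the deficit}

Fix a non-zero function $\beta\in C_c^\infty((1/2,1))$ with $0\le\beta\le1/2$. Let
$\delta\in(0,1/2]$, let $N$ be a positive integer multiple of $2\pi/\log2$, and let $N'\ge N$. To
any set $\Rcal$ of dyadic numbers we associate the datum $u_0^\Rcal=(v_0,z_0)$, equal to $(0,-2)$
for $x\le0$ and given for $x>0$ by
\begin{equation}
v_0(x):=\delta\,\sin(N\log x)+\sum_{r\in\Rcal}\beta(x/r)\,\sin(N'x/r),\qquad z_0:=\kappa\,v_0^2 .
\label{data}
\end{equation}
The term indexed by $r$ is called the {\bf packet at scale} $r$; it is supported in $(r/2,r)$.
Rescaling by a dyadic number $r$ changes $u_0^\Rcal$ into $u_0^{\Rcal/r}$. For $x>0$ we have
\begin{equation}
w=0,\qquad |v_0|\le1,\qquad |v_0'(x)|\le CN'/x,\qquad |V_0(x)|\le Cx/N,
\label{dataprop}
\end{equation}
with an absolute constant $C$. Outside the packets, $|v_0'(x)|\le N/x$. When $\Rcal=\emptyset$, the
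last bound improves to $|V_0(x)|\le\delta x/N$.

The two regimes will be told apart by the {\bf deficit}
$$
D(t,x):=Z_0(x+t)-Z(t,x).
$$
By \eqref{pot}, it satisfies
\begin{equation}
(\del_t-\del_x)D=z+f_2(u)-\eps\,z_x,\qquad D(0,\cdot)=0,\qquad |\del_xD|\le4 .
\label{deficit}
\end{equation}
In view of \eqref{zf}, $D$ is essentially the integral of $w$ along the lines of slope $-1$. We set
$$
J(\eps,u_0):=D(1,0).
$$
The next lemma says that the deficit is small beyond the reach of the slow waves. Its proof is the
relative entropy argument of Dafermos and DiPerna; see \cite[Chapter 5]{Dafermos}. Constants may
depend on $s$.

\begin{lemma} {\rm (The region to the right.)}
\label{right}
Let $x_0\in[0,1]$, $X:=x_0+4s$, and $L\ge1$ with $\nu L\le1/4$. Suppose that, on the interval
$[x_0+s,8]$, the datum satisfies $w=0$, $|v_0|\le1$, and $|v_0'|\le L$. Then, for $\eps\le1$,
$$
\sup_{0\le t\le2}|D(t,X)|\le C(L)\,\eps^{1/4}+C\nu .
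$$
\end{lemma}

\begin{proof}
Extend $v_0$ by constants outside $[x_0+s,8]$, and let $\overline v$ solve
$\overline v_t+\lam(\overline v)\,\overline v_x=0$ with these data. For $t\le2$ we have
$|\overline v|\le1$ and $|\overline v_x|\le2L$. By \eqref{RI}, the function
$\ub:=(\overline v,\kappa\overline v^2)$, on which $w=0$, is a Lipschitz continuous solution of
\eqref{hyp}. Therefore
$$
\del_t\eta(u|\ub)+\del_x\psi(u|\ub)\le CL\,\eta(u|\ub)+\eps\,\big(D\eta(u)-D\eta(\ub)\big)\,u_{xx}.
$$
Let $\zeta_1(y):=\min(y_+,1)$ and
$$
\zeta(t,x):=\zeta_1\Big(\frac{x-x_0-s-st}s\Big)\,\zeta_1(8-2t-x).
$$
By \eqref{speed} we have $\zeta_t\,\eta(u|\ub)+\zeta_x\,\psi(u|\ub)\le0$. We multiply by $\zeta^2$,
integrate the last term by parts, and use Young's inequality, to get
$$
\frac d{dt}\int\zeta^2\,\eta(u|\ub)\,dx+\frac\eps4\int\zeta^2\,|u_x|^2\,dx
\le CL\int\zeta^2\,\eta(u|\ub)\,dx+C(L)\,\eps .
$$
The first integral vanishes at $t=0$, and $\zeta=1$ on
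$\Omega:=\{0\le t\le2,\ X\le x\le7-2t\}$. Hence
$$
\iint_\Omega\big(|u-\ub|+\eps\,|u_x|\big)\,dxdt\le C(L)\sqrt\eps .
$$
Moreover, $z+f_2=\GO(\nu)$ at $\ub$. The backward lines of slope $-1$ issuing from
$[0,2]\times[X,X+1]$ remain in $\Omega$. Integrating \eqref{deficit} along them, we find, for
$h\le1$,
$$
\int_X^{X+h}|D(t,x)|\,dx\le C(L)\sqrt\eps+C\nu h .
$$
Since $|\del_xD|\le4$, the choice $h=\eps^{1/4}$ gives the result.
\end{proof}

\section{Solutions below the threshold}
\label{S4}

\subsection{A sup-norm estimate}

However small $\eps$ is, the viscosity destroys the oscillations that lie close enough to the
origin, and this raises $w$. The point of the next statement is that the increase is
$\GO(\kappa\delta^2)$, with a constant {\sl independent of the frequencies.}

\begin{proposition} {\rm (Absence of ignition.)}
\label{quiet}
There is an absolute constant $C_1\ge1$ such that the following holds, provided $\kappa$ is less
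than an absolute constant and
\begin{equation}
\theta:=2\,C_1\,\kappa\,\delta^2 .
\label{theta}
\end{equation}
Let $\nu$ be small enough in terms of $\theta$ and $N'$, and let $\Rcal$ be finite. Then, for every
sufficiently small dyadic $\eps$, the solution of \eqref{visc} with datum $u_0^\Rcal$ satisfies
$w\le\theta$ for all $t\ge0$ and $x\in\RR$.
\end{proposition}

\begin{corollary}
\label{quietcor}
If, in addition, $\nu$ is small enough in terms of $s$, then $J(\eps,u_0^\Rcal)\le8\theta s$ for
every finite $\Rcal$ and every sufficiently small dyadic $\eps$.
\end{corollary}

\subsection{Proof of the sup-norm estimate}

\noindent{\bf Proof of Proposition~\ref{quiet}.}
It is enough to consider the solution associated with the {\sl cold} flux. Indeed, its component
$v$ solves a scalar equation, so that $|v|\le1$; once $w\le\theta$ is known, it is also the solution
associated with \eqref{flux}. After rescaling we may assume that $\eps=1$ and that all packets have
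scales at least $G$, where $G$ is as large as we wish. In Steps 1 to 3, all constants are absolute.

\subsubsection*{Step 1. The equation for $w$.}
Inserting $z=\alpha(v,w)$ in the second equation of \eqref{visc}, and using \eqref{RI} together with
the first equation, we obtain
\begin{equation}
w_t+c\,w_x-w_{xx}=\frac{2\kappa\,\chi(w)}{\alpha_w}\,v_x^2,\qquad
c:=\frac{\Phi_w-\alpha_{ww}\,w_x-2\,\alpha_{vw}\,v_x}{\alpha_w}.
\label{weq}
\end{equation}
By Item 1 of Lemma~\ref{std}, we have $|c|\le C\kappa\le1/2$ for $t\ge1$.

\subsubsection*{Step 2. The source term vanishes on the left.}
We claim that, for some absolute constant $T_0\ge1$,
\begin{equation}
\chi(w)=0\qquad\text{for } t\ge T_0,\quad x\le-t/2 .
\label{left}
\end{equation}
The function $Y(t,x):=\int_{-\infty}^x(z+2)\,dy$ solves $Y_t+\widetilde c\,Y_x=Y_{xx}$, where
$\widetilde c:=(f_2-4\kappa\Lambda)/(z+2)$ satisfies $|\widetilde c|\le C\kappa\le1/8$. Since
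$Y(0,x)\le4x_+$, the maximum principle gives $Y\le Ce^{(x+t/4)/8}$. In particular,
$Y\le Ce^{-t/32}$ for $x\le-t/2$. Since $z+2$ is non-negative and is uniformly Lipschitz continuous
for $t\ge1$, it follows that $z+2\le Ce^{-t/64}$ there. As $w\le z$, this proves \eqref{left}.

\subsubsection*{Step 3. The case $\nu=0$, $\Rcal=\emptyset$.}
In this case $|v|\le\delta$. Let us first compare $u$ with the solution having the same datum and
the decoupled flux $\widetilde f:=(-v,\kappa\Lambda z^2)$. The second component of the latter
solution is at most $\kappa\delta^2$, and $|f(u)-\widetilde f(u)|\le C\kappa\delta^2$. By
\eqref{weighted},
\begin{equation}
w\le z\le C\kappa\delta^2\qquad\text{for } t\le T_0 .
\label{short}
\end{equation}

Next, $v(t,x)=(\Gamma_t*v_0)(y)$, where $\Gamma_t$ is the heat kernel and $y:=x+t$. In the region
$t\ge1$, $x\ge-t/2$, the number $y$ is comparable to $\sqrt{x^2+t^2}$, and $\sqrt t\le2y$. Since
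$v_x=\Gamma_t''*V_0$ and $|V_0(x)|\le\delta|x|/N$, we have
$$
|v_x|\le C\delta\,\frac y{Nt}.
$$
We can also split $v_0$, by a smooth cut-off, into a part supported in $(-\infty,y/2]$ and a part
whose derivative is at most $C\delta N/y$. The first part contributes at most
$2\delta\,\Gamma_t(y/2)\le C\delta/y$ to $v_x$, whence
$$
|v_x|\le C\delta\,\frac Ny .
$$
Set $M:=(x^2+t^2)/N^2$. The two bounds give $v_x^2\le C\delta^2\min(M/t^2,1/M)$. Together with
\eqref{left}, this shows that the right-hand side of \eqref{weq} is at most
$C\kappa\delta^2M/(t+M)^2$ for all $t\ge T_0$ and $x\in\RR$.

We now construct a bounded supersolution. For $W_1:=t/(t+M)$ and $|c|\le1/2$, we compute
$$
\del_tW_1=\frac{M-2t^2/N^2}{(t+M)^2},\qquad
|c\,\del_xW_1|\le\frac{M/2}{(t+M)^2},\qquad
\del_x^2W_1\le\frac{8t/N^2}{(t+M)^2}.
$$
Since $t+M\ge t\,(N^2+t)/N^2$, we have, for $t\ge1$,
$$
\frac{(2t^2+8t)/N^2}{(t+M)^2}\le\frac{10\,N^2}{(N^2+t)^2}=\frac d{dt}\,\frac{10\,t}{N^2+t}.
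$$
Hence $W:=W_1+10\,t/(N^2+t)$ satisfies
$$
0\le W\le11,\qquad W_t+c\,W_x-W_{xx}\ge\frac M{2\,(t+M)^2}.
$$
By \eqref{short} and the maximum principle, $w\le C\kappa\delta^2(1+W)$ for $t\ge T_0$. This
defines the constant $C_1$: in the present case,
\begin{equation}
w\le C_1\kappa\delta^2=\theta/2\qquad\text{for all } t\ge0,\ x\in\RR .
\label{half}
\end{equation}

\subsubsection*{Step 4. The general case: large times.}
We claim that, if $\nu N'$ is small enough,
\begin{equation}
|v_x(t,x)|\le C(N')/t\qquad\text{for } t\ge1,\quad x\ge-t/2 .
\label{grad}
\end{equation}
In the variable $y=x+t$, the function $v$ solves $v_t+\nu\,v\,v_y=v_{yy}$. Fix $t_0\ge1$. Let
$\widetilde v$ solve the same equation, with the datum $v_0$ multiplied by a cut-off function
which vanishes for $y\le t_0/16$ and equals $1$ for $y\ge t_0/8$. By \eqref{dataprop}, the new datum
has a Lipschitz constant at most $CN'/t_0$. The derivative $p:=\widetilde v_y$ satisfies
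$p_t+\nu\widetilde v\,p_y+\nu p^2=p_{yy}$. Comparison with the Riccati equation gives
$|p|\le2CN'/t_0$ for $t\le t_0$, provided $\nu\,CN'\le1/2$.

The difference $d:=v-\widetilde v$ solves $d_t+(c'd)_y=d_{yy}$ with $|c'|\le\nu\le1/8$, and it
vanishes initially for $y\ge t_0/8$. Therefore
$$
\int|d(t_0,y)|\,e^{y/8}\,dy\le e^{t_0/32}\int|d(0,y)|\,e^{y/8}\,dy\le Ce^{3t_0/64},
$$
so that the integral of $|d(t_0,\cdot)|$ over $\{y\ge t_0/2\}$ is at most $Ce^{-t_0/64}$. Since
$d_{yy}(t_0,\cdot)$ is bounded, interpolation shows that $d_y(t_0,\cdot)$ is exponentially small in
this region. This proves \eqref{grad}.

By \eqref{left} and \eqref{grad}, the right-hand side of \eqref{weq} is at most $C(N')/t^2$ for
$t\ge T_0$. Hence there is a time $T_1$, depending only on $\theta$ and $N'$, such that
\begin{equation}
\sup_x w(t,x)\le\sup_x w(T_1,x)+\theta/4\qquad\text{for } t\ge T_1 .
\label{late}
\end{equation}

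\subsubsection*{Step 5. The general case: bounded times.}
Let $t\le T_1$; we apply \eqref{weighted} twice. If $x\le G/4$, we compare $u$ with the solution in
Step 3. The two fluxes differ by $\GO(\nu)$ and the two data agree on $(-\infty,G/2]$, so that, by
\eqref{half},
$$
w(t,x)\le\theta/2+C(T_1)\,\big(\nu+e^{-G/4}\big).
$$
If $x\ge G/4$, we compare $u$ with the constant solution $u_0(x)$, on which $w=0$. By
\eqref{dataprop}, this gives $w(t,x)\le C(T_1)\,N'/G$. Thus $w\le3\theta/4$ for $t\le T_1$, if
$\nu$ is small and $G$ is large. In view of \eqref{late}, the proof is complete. \qed

\medskip
\noindent{\bf Proof of Corollary~\ref{quietcor}.}
Let $X:=4s$ and $h\in(0,1)$. We integrate \eqref{deficit} along the line from $(1-X,x+X)$ to $(1,x)$
and average over $x\in[0,h]$. Using \eqref{zf} and $w\le\theta$, we find
$$
D(1,0)\le D(1-X,X)+\big(\tfrac32\,\theta+C\nu\big)X+8h
+\frac1h\int_0^1\!\!\int_0^2\eps\,|z_x|\,dxdt .
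$$
The last term tends to $0$ with $\eps$, by Item 4 of Lemma~\ref{std}. Lemma~\ref{right} applies with
$x_0=0$ and $L=CN'/s$. Letting $\eps\to0$ along the dyadic numbers and then $h\to0$, we obtain
$\limsup D(1,0)\le6\theta s+C\nu\le7\theta s$. \qed

\section{Ignition}
\label{S5}

\subsection{Statement}

We now fix the first parameters. With $c_\beta:=\frac12\int\beta^2\,dx$ and the constant $C_1$ of
Proposition~\ref{quiet}, we choose $\delta\in(0,1/2]$ and $s$ so that
\begin{equation}
(2+16\,C_1)\,\delta^2<c_\beta,\qquad s:=\frac1{256\,C_1}.
\label{deltas}
\end{equation}
We then take $\kappa$ as small as required in Propositions~\ref{structure} and \ref{quiet}, and we
define $\theta\in(0,1)$ by \eqref{theta}. The remaining parameters will be chosen in the order
$$
\mu,\quad N,\quad \eps_*,\quad N',\quad \nu .
$$

\begin{proposition} {\rm (Ignition by a packet.)}
\label{ignite}
For every sufficiently small $\mu>0$ one can find $N$, $\eps_*\in(0,1)$, and $N'$ such that the
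following holds for all sufficiently small $\nu$. If $\Rcal$ is finite and $r$ is a sufficiently
small dyadic number, then
$$
J\big(\eps_*r,\ u_0^{\Rcal\cup\{r\}}\big)\ge16\,\theta s .
$$
\end{proposition}

The proof proceeds by induction on the dyadic scales. It relies on the following lemma, in which
the datum is any function with values in $K$. The second item states that a large enough deficit
prevents the oscillations from reaching the line $x=0$.

\begin{lemma} {\rm (Absorption of the oscillations.)}
\label{absorb}
There exists $\mu_*>0$ such that, whenever $0<\eps\le\mu\le\mu_*$ and $0\le\nu\le\mu$, every
solution of \eqref{visc} has the following two properties.

1. If $|v_0|\le\delta$, then $Z(1,0)\le2\kappa\delta^2$.

2. Suppose that $|V_0(x)|\le\mu^2|x|$ for all $x$, that $z_0\ge0$ for $x>0$, and that, for some
$X\in[4s,2]$,
$$
\sup_{0\le t\le2}D(t,X)\le\mu,\qquad D(1,0)\ge4\,\theta X .
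$$
Then $Z(2,0)\le Z(1,0)+\kappa\delta^2/8$.
\end{lemma}

\subsection{Proof of the absorption lemma}

We argue by contradiction. Consider a sequence of solutions with $\mu\to0$ which satisfy the
assumptions of one of the two items but not its conclusion. We omit the index of the sequence. By
Item 4 of Lemma~\ref{std}, $\eps|u_x|^2$ is bounded in $L^1_{loc}$, and so $\eps u_x\to0$ in
$L^2_{loc}$. After extracting a subsequence, $Z$ and $D$ converge locally uniformly to Lipschitz
continuous functions $Z^\infty$ and $D^\infty$, and $v^2$ converges weakly-$*$ to some $e\ge0$.
Since $f_2\ge-\kappa v^2-C\nu$, we deduce from \eqref{pot} that
\begin{equation}
\del_tZ^\infty\le\kappa\,e\quad\text{ almost everywhere.}
\label{Zt}
\end{equation}
We use the pair $(\widehat\eta,\widehat\psi)$ of Proposition~\ref{structure}. It satisfies
$\widehat\eta=v^2+o(1)$, $\widehat\psi=-v^2+o(1)$, and $D^2\widehat\eta\ge-o(1)$, uniformly on $K$.

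\subsubsection*{Step 1. Proof of Item 1.}
We pass to the limit in the weak form of \eqref{entid} for this pair, including the initial data.
This gives $(\del_t-\del_x)\,e\le0$, with initial value at most $\delta^2$. Hence $e\le\delta^2$.
By \eqref{Zt}, $Z^\infty(1,0)\le\kappa\delta^2$, which is a contradiction.

\subsubsection*{Step 2. No oscillation survives above the threshold.}
We turn to Item 2. Since $f_1$ vanishes for $v=0$, we can write $f_1=c\,v$ with $|c|\le2$, so that
$V_t+c\,V_x=\eps V_{xx}$. By the maximum principle,
$$
|V(t,x)|\le\mu^2\big(\sqrt{1+x^2}+3t\big).
$$
The equation for $V$ also reads
$$
f_1+v=-V_t+V_x+\eps V_{xx}.
$$
Its left-hand side is non-negative. Where $w\ge2\theta$, it is at least
$\mu\,(P+Q)\ge c_0\,\mu\,v^2$, with $c_0>0$ absolute. For any test-function $\zeta\ge0$ supported
in $\{t>0\}$, we therefore have
$$
c_0\,\mu\iint_{\{w\ge2\theta\}}v^2\,\zeta\,dxdt
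\le\iint V\,\big(\zeta_t-\zeta_x+\eps\zeta_{xx}\big)\,dxdt\le C(\zeta)\,\mu^2 .
$$
In other words,
\begin{equation}
v^2\,\mathbf 1_{\{w\ge2\theta\}}\to0\quad\text{ in } L^1_{loc}.
\label{kill}
\end{equation}

\subsubsection*{Step 3. No oscillation survives where the deficit is large.}
We may assume that $X$ converges to some $X^\infty$. Set
$$
H:=D-3\theta\,(X-x),\qquad \varphi:=H_+ .
$$
Then $H_x$ is bounded and, by \eqref{deficit}, $H_t-H_x=z+f_2-3\theta-\eps z_x$. Multiplying
\eqref{entid} by $\varphi$, we obtain
$$
\begin{aligned}
\del_t(\varphi\widehat\eta)+\del_x(\varphi\widehat\psi)
={}&\eps\,\del_x\big(\varphi\,\del_x\widehat\eta\big)-\eps\,\varphi_x\,\del_x\widehat\eta
-\eps\,\varphi\,D^2\widehat\eta\,(u_x,u_x)\\
&+\mathbf 1_{\{H>0\}}\Big((z+f_2-3\theta)\,\widehat\eta-\eps\,z_x\,\widehat\eta
+H_x\,(\widehat\eta+\widehat\psi)\Big).
\end{aligned}
$$
The terms which are linear in $\eps u_x$ tend to $0$ in the sense of distributions, and
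$\widehat\eta+\widehat\psi\to0$ uniformly. The term containing $D^2\widehat\eta$ is at most
$o(1)\,\varphi\,\eps|u_x|^2$. Finally, \eqref{zf} yields
$$
(z+f_2-3\theta)\,\widehat\eta\le C\,v^2\,\mathbf 1_{\{w\ge2\theta\}}+o(1),
$$
and the right-hand side tends to $0$ by \eqref{kill}. Since $\varphi$ converges locally uniformly to
$\varphi^\infty:=\big(D^\infty-3\theta(X^\infty-x)\big)_+$, we conclude that
$$
(\del_t-\del_x)\,(\varphi^\infty e)\le0 .
$$

Consider the region $\{0<t<2,\ x<X^\infty\}$. Every line of slope $-1$ enters it either through
$t=0$ or through $x=X^\infty$. The continuous function $\varphi^\infty$ vanishes on both of these
parts of the boundary, because $D^\infty(0,\cdot)=0$ and $D^\infty(\cdot,X^\infty)\le0$. Since $e$
is bounded and non-negative, it follows that $\varphi^\infty e=0$ almost everywhere in the region.

\subsubsection*{Step 4. Conclusion.}
By Step 3 and \eqref{Zt}, the function $Z^\infty(t,0)$ is non-increasing in $t\in(0,2)$ as long as
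$D^\infty(t,0)>3\theta X^\infty$. Now $D^\infty(t,0)=Z_0^\infty(t)-Z^\infty(t,0)$, and $Z^\infty_0$
is non-decreasing on $(0,\infty)$. So $D^\infty(t,0)$ is non-decreasing as long as it exceeds
$3\theta X^\infty$. Since $D^\infty(1,0)\ge4\theta X^\infty$, this is the case throughout $[1,2]$.
Hence $Z^\infty(2,0)\le Z^\infty(1,0)$, which is a contradiction. \qed

\subsection{Proof of Proposition~\ref{ignite}}

\subsubsection*{Step 1. Choice of the parameters.}
Let $\mu\le\mu_*$ be small enough for Proposition~\ref{structure}. Choose $N$ so large that
\eqref{dataprop} gives $|V_0(x)|\le\mu^2|x|$, and that $\int_1^2\sin^2(N\log x)\,dx\ge1/3$. Then
choose $\eps_*\le\mu$ so small that, with the constant of Lemma~\ref{right},
\begin{equation}
C(N/s)\,\eps_*^{1/4}\le\mu/2 .
\label{epsstar}
\end{equation}

Take for the moment $\nu=0$, and let $N'\to\infty$. The datum $u_0^{\{1\}}$ converges weakly-$*$ to
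a $K$-valued function which, for $x>0$, is given by
$$
v_0=\delta\sin(N\log x),\qquad z_0=\kappa\,\Big(\delta^2\sin^2(N\log x)+\frac12\,\beta(x)^2\Big).
$$
For this limiting datum we have $Z_0(1)\ge\kappa\,c_\beta$. With $\eps=\eps_*$, Item 1 of
Lemma~\ref{absorb} gives $Z(1,0)\le2\kappa\delta^2$. By \eqref{deltas}, the deficit at $(1,0)$ is
thus greater than $16\,C_1\kappa\delta^2=8\theta$. By Item 2 of Lemma~\ref{std}, we can fix $N'$ so
large that
\begin{equation}
J\big(\eps_*,u_0^{\{1\}}\big)>8\,\theta .
\label{seed}
\end{equation}
We also take $N'$ so large that every datum \eqref{data} satisfies
\begin{equation}
Z_0(2)-Z_0(1)=\kappa\int_1^2v_0^2\,dx\ge\kappa\delta^2/4 .
\label{fuel}
\end{equation}
This is possible because the interval $(1,2)$ contains either no packet or the packet at scale $2$.

Finally, let $\nu\le\mu$ be so small that \eqref{seed} persists, that Lemma~\ref{right} applies with
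$L=CN'/s$, and that the term $C\nu$ in that lemma is at most $\mu/2$.

\subsubsection*{Step 2. Induction on the scales.}
Let $\Rcal$ be finite and let $r<1$ be a small dyadic number. Consider the solution with datum
$u_0^{\Rcal\cup\{r\}}$ and viscosity $\eps_*r$. For $j\ge0$, denote by $D_j$ the deficit of this
solution after rescaling by $2^jr$, and set $X_j:=2^{-j}+4s$. We claim that, if $r$ is small enough,
\begin{equation}
D_j(1,0)\ge4\,\theta X_j\qquad\text{for all } j\ge0 .
\label{induction}
\end{equation}
The proposition follows by taking $2^jr=1$.

After rescaling by $r$, the viscosity is $\eps_*$, and the datum converges weakly-$*$ to
$u_0^{\{1\}}$ as $r\to0$. Since $X_0\le2$, the case $j=0$ follows from \eqref{seed} and Item 2 of
Lemma~\ref{std}.

Suppose that \eqref{induction} holds for some $j$, and rescale by $2^jr$. The viscosity becomes
$2^{-j}\eps_*$, and the packet at scale $r$ is now supported in $(0,2^{-j})$. We apply
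Lemma~\ref{right} with $x_0=2^{-j}$, and we distinguish between two cases.
\begin{itemize}
\item If the interval $[x_0+s,8]$ meets no packet, we can take $L=N/s$. Then \eqref{epsstar} gives
$|D_j(t,X_j)|\le\mu$ for $t\le2$.
\item Otherwise, the interval meets a packet coming from $\Rcal$, so that $16\cdot2^jr\ge\min\Rcal$.
The viscosity is then at most $16\,r/\min\Rcal$. Taking $L=CN'/s$, we again find
$|D_j(t,X_j)|\le\mu$, provided $r$ is small enough, independently of $j$.
\end{itemize}
All the assumptions of Item 2 of Lemma~\ref{absorb} are thus satisfied. Together with \eqref{fuel},
it yields
$$
\begin{aligned}
D_j(2,0)&=D_j(1,0)+\big(Z_0(2)-Z_0(1)\big)-\big(Z(2,0)-Z(1,0)\big)\\
&\ge4\,\theta X_j+\kappa\delta^2/8 .
\end{aligned}
$$
By \eqref{theta} and \eqref{deltas}, $\kappa\delta^2/8=16\,\theta s$. Hence
$$
D_{j+1}(1,0)=\tfrac12\,D_j(2,0)\ge2\,\theta\,(X_j+4s)=4\,\theta X_{j+1},
$$
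which completes the induction. \qed

\section{Divergence of the viscous approximations}
\label{S6}

\subsection{Proof of Theorem~\ref{main}}

We take the parameters as in Section~\ref{S5}, with $\nu>0$ so small that
Proposition~\ref{structure}, Corollary~\ref{quietcor}, and Proposition~\ref{ignite} all apply.
Property 1 of the theorem follows from Proposition~\ref{structure} and Lemma~\ref{std}.

\subsubsection*{Step 1. Construction of the datum.}
We define inductively finite sets $\Rcal_n$ and numbers $\varrho_n>0$, starting with
$\Rcal_0:=\emptyset$ and $\varrho_0:=1$. By Proposition~\ref{ignite}, there is a dyadic number
$r_n<\varrho_{n-1}$ such that, with $\Rcal_n:=\Rcal_{n-1}\cup\{r_n\}$ and $\eps_n^+:=\eps_*r_n$,
$$
J\big(\eps_n^+,u_0^{\Rcal_n}\big)\ge16\,\theta s .
$$
By Corollary~\ref{quietcor}, there is $\eps_n^-<\eps_n^+$ such that
$$
J\big(\eps_n^-,u_0^{\Rcal_n}\big)\le8\,\theta s .
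$$
By Item 2 of Lemma~\ref{std}, we can find $\varrho_n\le r_n/2$ with the following property: any
$K$-valued modification of $u_0^{\Rcal_n}$ inside $(0,\varrho_n)$ changes each of these two values
of $J$ by at most $\theta s$.

Let $\Rcal:=\bigcup_n\Rcal_n$ and $u_0:=u_0^\Rcal$. This datum differs from $u_0^{\Rcal_n}$ only
inside $(0,\varrho_n)$. Therefore $\eps_n^\pm\to0$ and
\begin{equation}
J(\eps_n^-,u_0)\le9\,\theta s,\qquad J(\eps_n^+,u_0)\ge15\,\theta s\qquad\text{for all } n .
\label{osc}
\end{equation}

\subsubsection*{Step 2. A continuum of limits.}
The map $\eps\mapsto J(\eps,u_0)$ is continuous. By \eqref{osc}, for every
$\sigma\in[9\theta s,15\theta s]$ there are $\eps_n\in[\eps_n^-,\eps_n^+]$ such that
$J(\eps_n,u_0)=\sigma$. By Theorem~\ref{DP}, a subsequence of $u^{\eps_n}$ converges in $L^1_{loc}$
to an entropy solution $u_\sigma$ with datum $u_0$. By Item 4 of Lemma~\ref{std}, the potentials
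converge locally uniformly to the potential $(V_\sigma,Z_\sigma)$ of $u_\sigma$. Hence
$$
Z_\sigma(1,0)=Z_0(1)-\sigma .
$$
The left-hand side is determined by the restriction of $u_\sigma$ to $[0,1]\times[-1,1]$. The
solutions $u_\sigma$ are therefore pairwise distinct on this rectangle, and the family $u^\eps$ has
no limit in the sense of distributions. This proves Property 3.

\subsubsection*{Step 3. Truncation.}
By \eqref{dataprop}, $u_0$ is smooth away from the origin and $|u_0'(x)|\le C/|x|$. Let us modify it
smoothly for $x\ge R$, within $K$, so that it equals $(0,-2)$ for $x\ge R+1$. By \eqref{weighted},
after rescaling by $\eps$, this changes $u^\eps$ on $[0,1]\times[-1,1]$ by at most
$Ce^{(C+1-R)/\eps}$. If $R$ is large, the limits on this rectangle are unaffected. After extracting
further subsequences by Theorem~\ref{DP}, we see that Property 3 still holds. Property 2 now holds
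as well, and the proof is complete. \qed

\subsection{Proof of Corollary~\ref{small}}

Let $p_n:=(2^{-n},0)$ and $h_n:=2^{-n}/20$ for $n\ge1$. The squares $p_n+h_nK'$ are pairwise
disjoint. Let $\zeta$ be a smooth function, supported in the interior of $K'$ and equal to $1$ near
$K$. By Theorem~\ref{main}, there are a flux $f^0+g_n$ with $\|g_n\|_{C^n}\le h_n^{2n}$ and a
corresponding datum $\widetilde u_0^{\,n}$. Set
$$
F(u):=f^0(u)+\sum_{n\ge1}h_n\,(\zeta g_n)\Big(\frac{u-p_n}{h_n}\Big),\qquad
u_0^n:=p_n+h_n\,\widetilde u_0^{\,n}.
$$
The series converges in every $C^m$ norm, and $F-f^0$ vanishes to infinite order at the origin. Near
the origin, $F$ is therefore strictly hyperbolic, and it has a uniformly convex entropy by the
Goursat construction in the proof of Proposition~\ref{structure}. We keep only the large values of
$n$.

A $K$-valued function $\widetilde u$ solves \eqref{visc} with the flux $f^0+g_n$ if and only if
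$p_n+h_n\widetilde u$ solves it with the flux $F$. The same change of variables turns every convex
entropy of $F$ into a convex entropy of $f^0+g_n$ on $K$. The conclusions of Theorem~\ref{main} thus
carry over to $F$ and $u_0^n$, and all the solutions take their values in $p_n+h_nK$. \qed

\begin{rema}
\rm The flux $F$ is genuinely nonlinear on each rectangle $p_n+h_nK$, but it is infinitely
degenerate at the origin. Our argument does not decide whether data of arbitrarily small amplitude
can lead to nonuniqueness for a fixed flux that is nondegenerate in the sense of
\cite{GlassLeFloch}. We also do not claim that the solutions $u_\sigma$ have locally bounded
variation for $t>0$.
\end{rema}

\end{document}
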